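\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,left=3cm,right=3cm,top=3cm]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\Al}{\mathbb A}
\newcommand{\F}{\mathcal F}
\newcommand{\Li}{\mathcal L}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\Res}{\mathcal R}
\newcommand{\Out}{\mathcal O}
\newcommand{\bu}{\bar u}
\newcommand{\by}{\bar y}

\title{Universal dynamics in a single semilinear parabolic PDE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
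\maketitle

\begin{abstract}
Rigorous integrators certify individual orbits of parabolic PDEs, with connecting orbits and chaotic sets as the main targets. We ask which such objects a given equation can contain, and show that one explicit scalar equation in one space dimension already contains a dense set of all finite-dimensional flows. It is the Swift--Hohenberg equation with the Kuramoto--Sivashinsky nonlinearity added, with fixed constant coefficients and no forcing. Every smooth vector field on every closed manifold is realized on an exponentially attracting invariant manifold, up to an arbitrarily small $C^r$ error, a constant rescaling of time and spatial translations. This holds on the line and on every sufficiently long circle. The vector field is encoded in the initial data, as a bound state of finitely many kinks. In particular, the equation has Lorenz attractors, hyperbolic strange attractors of arbitrarily large dimension, and the connecting orbits of any Morse--Smale flow. The proof is not computer-assisted.
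\end{abstract}

\begin{center}
{\bf\small Keywords}\\
{\small Parabolic PDEs $\cdot$ Realization of vector fields $\cdot$ Strange attractors $\cdot$ Kinks}\\[1ex]
{\bf\small Mathematics Subject Classification (2020)}\\
{\small 35K58 $\cdot$ 35K30 $\cdot$ 35B42 $\cdot$ 37L25 $\cdot$ 37D45}
\end{center}

\section{Introduction}

A growing part of the dynamics of parabolic PDEs is within reach of rigorous numerics. In~\cite{BB}, van den Berg and Breden validate long orbit segments, as well as convergence to stable steady states, for one-dimensional scalar equations
\begin{equation}\label{eq:class}
\partial_t u=(-1)^{J+1}\partial_x^{2J}u+\sum_{j=0}^{2J-1}\partial_x^j g^{(j)}(u),
\end{equation}
where the $g^{(j)}$ are polynomials. Their longer-term goal is to obtain the connecting orbits which organize the global dynamics. This paper addresses a question underlying that program: which invariant sets are there to be found in an equation of the form~\eqref{eq:class}?

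In two cases the possibilities on a circle are very limited. If $J=1$, a Poincar\'e--Bendixson theorem holds~\cite{FMP}. If the equation is a gradient flow, like the Swift--Hohenberg and Ohta--Kawasaki examples of~\cite{BB}, limit sets consist of steady states. Beyond these cases, a computer-assisted proof gives a horseshoe for the Kuramoto--Sivashinsky equation at a specific parameter value~\cite{WZ}. A horseshoe was also obtained recently for a forced Navier--Stokes flow~\cite{Cad}.

A first family of general results consists of realization theorems, in which one starts from a vector field and builds a PDE around it. The freedom may lie in a space-dependent nonlinearity in dimension at least two~\cite{Pol}, in the nonlinearity and the domain~\cite{DP}, in a nonlocal term~\cite{FP}, or in the sources and parameters of a system~\cite{Vak}. In~\cite{Waves} vector fields are realized by a chain of kinks, with the initial profile of an auxiliary field as an infinite-dimensional parameter. A specially designed reaction--diffusion system which simulates every Turing machine is constructed in~\cite{CR}.

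A second family, to which our approach belongs, relies on the weak interaction of localized structures~\cite{Ei,ZM}. Turaev and Zelik used it to prove chaos in a complex Ginzburg--Landau equation with broken phase symmetry~\cite{TZ}. Chaotic front motion in multi-component systems is derived from nilpotent singularities in~\cite{CHR}. These works produce particular kinds of chaos in systems of equations.

We show that arbitrary dynamics requires no freedom in the equation at all. Consider
\begin{equation}\label{eq:PDE}
\partial_t u=-(1+\partial_x^2)^2u+\alpha u-u^3-\beta u\,\partial_xu,\qquad x\in\TT_L,
\end{equation}
where $\alpha>1$, $\TT_L=\RR/L\ZZ$, and $\TT_\infty=\RR$. This is~\eqref{eq:class} with $J=2$. It combines the first example of~\cite{BB} with the nonlinearity of the last one. The phase space is $\mathcal H_L=\sqrt{\alpha-1}+H^1(\TT_L)$. We set
\[
q=2(\alpha-1)^{-1/2},\qquad b=\beta(\alpha-1)^{-1/4},\qquad \Delta(\nu)=\nu^4+q\nu^2+b\nu+2 .
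\]
For small $q$ and $b$, the roots of $\Delta$ are $-a\pm i\omega_1$ and $a\pm i\omega_2$, with $a,\omega_1,\omega_2>0$.

\begin{theorem}\label{th:main}
There exists $\epsilon_0>0$ with the following property. Fix $\alpha$ and $\beta$ such that $q\le\epsilon_0$, $|b|\le\epsilon_0$ and $\omega_2/\omega_1$ is irrational. Let $X$ be a smooth vector field on a closed manifold $M$, let $r\ge1$ be an integer, and let $\varepsilon>0$. Then there is $L_0$ such that, for every $L\in[L_0,\infty]$, there are $\kappa>0$, a vector field $\tilde X$ on $M$ and maps $\Phi:M\to\mathcal H_L$, $c:M\to\RR$ satisfying:
\begin{enumerate}
\item[(i)] $\|\tilde X-X\|_{C^r}<\varepsilon$.
\item[(ii)] The map $(z,s)\mapsto\Phi(z)(\cdot-s)$ is a $C^r$ embedding of $M\times\TT_L$ onto a manifold $\M\subset\mathcal H_L$. The function $u(t,x)=\Phi(z(t))(x-s(t))$ solves~\eqref{eq:PDE} whenever
\[
\dot z=\kappa\tilde X(z),\qquad \dot s=c(z).
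\]
\item[(iii)] Every solution starting sufficiently close to $\M$ is global, stays close to $\M$, and converges exponentially in $H^1$ to one of the solutions in (ii).
\end{enumerate}
\end{theorem}

\begin{remark}
Comparing coefficients in $\Delta$ gives $2a(\omega_2^2-\omega_1^2)=b$. Thus $\omega_2/\omega_1$ is analytic in $(q,b)$ and equals $1$ exactly when $b=0$. For each large $\alpha$, the theorem therefore applies to all small $\beta$ outside a countable set. For each $\beta\ne0$, it applies to all large $\alpha$ outside a countable set. By the results recalled above, it fails for $\beta=0$, and no equation~\eqref{eq:class} of lower order has this property.
\end{remark}

To our knowledge, no fixed scalar, local and translation-invariant parabolic equation in one dimension was previously known to be universal in this sense.

Let us describe the mechanism informally. The profiles $\Phi(z)$ consist of many widely spaced kinks, which interact through oscillatory tails. When $\beta\neq0$, increasing and decreasing kinks respond to the two different frequencies $\omega_1$ and $\omega_2$. By choosing how many oscillations separate them, we bind three kinks into a stable group that moves like one kink with a prescribed friction, which may be \emph{negative}. From such groups we assemble a row of linear springs and dampers with arbitrary real coefficients, which we call a ladder. A suitable ladder has a large Jordan block at zero and an otherwise stable spectrum. A few weakly nonlinear dampers then unfold this block into a prescribed scalar ODE of high order, and such ODEs contain every flow.

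Section~\ref{sec:prelim} collects the tools on invariant manifolds. Section~\ref{sec:PDE} reduces the PDE to a chain of kinks, and Section~\ref{sec:chains} builds ladders out of chains. In Section~\ref{sec:ladders} we show that ladders are universal, which completes the proof. Consequences are discussed in Section~\ref{sec:appl}.

\section{Preliminaries}\label{sec:prelim}

From now on $M$, $X$, $r$ and $\varepsilon$ are fixed, and $k=r+1$. A matrix or a polynomial is called \emph{stable} if all its eigenvalues or roots have negative real part.

\subsection{Normally attracting manifolds}

Let $F$ be a $C^k$ vector field on an open subset of a Euclidean space, with flow $\phi^t$. Let $\N$ be a closed invariant $C^k$ submanifold, and let $N^t(z)$ be the map induced by $D\phi^t(z)$ on the quotient of the ambient space by $T_z\N$. We call $\N$ \emph{normally attracting} if, for some $C,c_0>0$ and all $z\in\N$, $t\ge0$,
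\begin{equation}\label{eq:NA}
\|N^t(z)\|\le Ce^{-c_0t}\min\bigl\{1,\|(D\phi^t|_{T_z\N})^{-1}\|^{-1}\bigr\}^k .
\end{equation}
We use two classical facts~\cite{Fen71,HPS}. Such a manifold is Lyapunov stable, and nearby orbits converge exponentially to orbits on it. Moreover, every vector field $C^k$-close to $F$ near $\N$ has a normally attracting manifold $C^k$-close to $\N$.

\begin{definition}
The field $F$ \emph{carries} $X$ if there are $\kappa>0$ and a $C^k$ embedding $\iota$ of $M$, whose image is a normally attracting invariant manifold, such that $\|\kappa^{-1}\iota^*F-X\|_{C^r}<\varepsilon$.
\end{definition}

This property is $C^k$-open. It is invariant under changes of coordinates and under multiplication of $F$ by a positive constant. It also survives the addition of stable fast variables.

\begin{lemma}\label{lem:fast}
Consider $\dot z=F_\delta(z,\zeta)$, $\delta\dot\zeta=G_\delta(z,\zeta)$, where $(F_\delta,G_\delta)\to(F,G)$ in $C^\infty_{\rm loc}$ along a sequence $\delta\to0^+$. Assume that, for $z$ in an open set, $G(z,\zeta_0(z))=0$ and $D_\zeta G(z,\zeta_0(z))$ is stable, with $\zeta_0$ smooth. If $F(z,\zeta_0(z))$ carries $X$ in this set, then the full system carries $X$ for small $\delta$.
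\end{lemma}
\begin{proof}
In the time $t/\delta$, the system is a small perturbation of $(0,G)$. By Fenichel's theorem~\cite{Fen71,Fen79}, over any relatively compact open set it has a locally invariant graph $\zeta_\delta$, with $\zeta_\delta\to\zeta_0$ in $C^{k+1}$. In the original time, the normal bundle of this graph contracts at a rate of order $1/\delta$. The induced field $F_\delta(z,\zeta_\delta(z))$ carries $X$ by openness. In the full space, the normal cocycle of the resulting manifold is block triangular, and both diagonal blocks satisfy~\eqref{eq:NA}. By variation of constants, so does the whole cocycle, with a smaller $c_0$.
\end{proof}

\subsection{An invariant graph theorem}

For the PDE we need the following form of the graph transform, whose constants do not depend on the Banach space $E$.

\begin{lemma}\label{lem:graph}
Given $N$, $j\ge1$ and $C$, there are $\eta_0,C'>0$ with the following property. On $\RR^N\times\{v\in E:\|v\|\le1\}$, let
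\[
S(s,v)=\bigl(s+h_1(s,v),\,B(s)v+h_2(s,v)\bigr),
\]
where $B(s)$ is linear, $\|B(s)\|\le\frac14$, $\|B\|_{C^{j+1}}\le C$ and $\|h_1\|_{C^{j+1}}+\|h_2\|_{C^{j+1}}\le\eta\le\eta_0$. Then the points having a full backward orbit form the graph of a function $w$ with $\|w\|_{C^j}\le C'\eta$. Each forward orbit converges exponentially to an orbit on this graph, which starts within $C'\|v-w(s)\|$ of its initial point $(s,v)$.
\end{lemma}
\begin{proof}
Define $\Gamma w$ by $(\Gamma w)(s+h_1(s,w(s)))=B(s)w(s)+h_2(s,w(s))$. Consider the class of $w$ with $\|D^iw\|\le A^{i+1}\eta$ for $i\le j+1$. If $A$ is large and then $\eta_0$ is small, the $i$-th derivative of each term on the right is at most $\frac13A^{i+1}\eta$. The change of variable on the left is $O(\eta)$-close to the identity in $C^{j+1}$, so $\Gamma$ preserves the class. Moreover, for such $w$ and $(s',v')=S(s,v)$,
\[
\|v'-\Gamma w(s')\|\le\tfrac12\|v-w(s)\|.
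\]
Hence $\Gamma$ is a contraction in $C^0$, and by interpolation its iterates converge in $C^j$ to a fixed point $w$. The same inequality shows that full backward orbits lie on the graph of $w$.

The map $S_0(s)=s+h_1(s,w(s))$ has an inverse with Lipschitz constant at most $\frac32$. A forward orbit satisfies $|s_{n+1}-S_0(s_n)|\le2^{-n}\|v_0-w(s_0)\|$. Therefore $S_0^{-n}s_n$ converges, and its limit gives the required orbit on the graph.
\end{proof}

\section{From the PDE to a chain of kinks}\label{sec:PDE}

In this section we reduce Theorem~\ref{th:main} to a statement about an explicit ODE. Rescaling $u$, $x$ and $t$ by $(\alpha-1)^{1/2}$, $(\alpha-1)^{-1/4}$ and $(\alpha-1)^{-1}$ turns~\eqref{eq:PDE} into
\[
\partial_tu=\F(u):=-u''''-qu''+u-u^3-buu' .
\]
This equation is invariant under $u(x)\mapsto-u(-x)$. We write $\langle\cdot,\cdot\rangle$ for the $L^2$ product.

\subsection{Stable kinks}

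The existence of kinks for $b=0$ is well known, see~\cite{PT}. We also need their nondegeneracy.

\begin{lemma}\label{lem:kink0}
For $q=b=0$ there is an odd steady state $U$ with $U(\pm\infty)=\pm1$ such that $\partial_x^4+3U^2-1$ is nonnegative, with kernel spanned by $U'$.
\end{lemma}
\begin{proof}
Minimize $\mathcal E(u)=\int_\RR\frac12(u'')^2+\frac14(1-u^2)^2$ over odd $u\in H^2_{\rm loc}$. Minimizing sequences are bounded in $H^2_{\rm loc}$, so a minimizer $U$ exists, and it is a steady state. As its energy is finite, $U$ is close to $1$ or to $-1$ in $H^2(n,n+1)$ for large $n$. Up to a change of sign, $U(\pm\infty)=\pm1$. The convergence is exponential because $\pm1$ are hyperbolic equilibria of the stationary ODE. With $W=|1-U^2|$,
\[
\|W\|_2^2\le4\,\mathcal E\bigl(\tanh(2x/3)\bigr)=4\Bigl(\frac{64}{405}+\frac12\Bigr)<\frac83 .
\]
The convolution kernel $G$ of $(\partial_x^4+2)^{-1}$ satisfies $\|G\|_2^2=\frac1{2\pi}\int(\xi^4+2)^{-2}d\xi=\frac38\,2^{-9/4}$.

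We now apply the Birman--Schwinger principle. Suppose that $\partial_x^4+3U^2-1$ has $n$ nonpositive eigenvalues. Then $\partial_x^4+2\le3W$ on a space of dimension $n$, so $3W^{1/2}(\partial_x^4+2)^{-1}W^{1/2}$ has at least $n$ eigenvalues in $[1,\infty)$. Its Hilbert--Schmidt norm gives
\[
n\le9\iint W(x)G(x-y)^2W(y)\,dx\,dy\le9\|W\|_2^2\|G\|_2^2<9\cdot2^{-9/4}<2 .
\]
Since $U'$ is in the kernel and the essential spectrum is $[2,\infty)$, the lemma follows.
\end{proof}

As $U'$ is even, the linearization is invertible on odd functions. For small $(q,b)$, the implicit function theorem gives odd steady states $U_1$ near $-U$ and $U_2$ near $U$, called kinks of \emph{type} $1$ and $2$. Set $\Li_\tau=D\F(U_\tau)$. By Lemma~\ref{lem:kink0} and continuity, there is $c_0>0$ with
\begin{equation}\label{eq:coer}
-\langle\Li_\tau v,v\rangle+\langle U_\tau',v\rangle^2\ge c_0\|v\|_{H^2}^2,\qquad \tau=1,2 .
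\end{equation}
These requirements determine $\epsilon_0$.

By~\eqref{eq:coer}, the operator $\tilde\Li_\tau=\Li_\tau-U_\tau'\langle U'_\tau,\cdot\rangle$ is invertible, and $\tilde\Li_\tau U_\tau'=-\|U_\tau'\|_2^2U_\tau'$. Hence the even function $\Psi_\tau=-(\tilde\Li_\tau^*)^{-1}U_\tau'$ satisfies
\[
\langle\Psi_\tau,U_\tau'\rangle=1,\qquad\Li_\tau^*\Psi_\tau=0 .
\]
At each end, $U_\tau-U_\tau(\pm\infty)$ and $\Psi_\tau$ are nonzero decaying solutions of ODEs with hyperbolic limits, all of whose decaying modes have the same rate $a$. Each of them therefore equals a \emph{nonzero} decaying solution of the limiting linear equation, up to an error $O(e^{-3a|x|/2})$, with the same bound for all derivatives~\cite[Ch.~3 and~13]{CL}.

\subsection{The interaction law}

Let $N$ be even. Place kinks at $s_1<\dots<s_N$, with type $\tau(j)=1$ for odd $j$ and $\tau(j)=2$ for even $j$. We write the gaps as
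\[
\ell_j=s_{j+1}-s_j=\Lambda+y_j ,
\]
where $y$ ranges over a fixed bounded set, $\Lambda$ is large and $L\ge(N+2)\Lambda$. All constants below are independent of $\Lambda$ and $L$. Define
\[
\bu_s=1+\sum_{j=1}^NU_{\tau(j)}(\cdot-s_j),\qquad \varphi_j=U_{\tau(j)}'(\cdot-s_j),\qquad\psi_j=\Psi_{\tau(j)}(\cdot-s_j).
\]
If $L<\infty$, the decaying functions $\bu_s-1$, $\varphi_j$ and $\psi_j$ are replaced by their $L$-periodizations. The gap closing the circle then has length at least $2\Lambda$.

\begin{lemma}\label{lem:law}
The residual $\Res_s=\F(\bu_s)$ and each of its derivatives in $s$ are $O(\sqrt\Lambda e^{-a\Lambda})$ in $L^2$. There are complex numbers $C_1,C_2\ne0$ such that, with $F_\tau(\ell)=\operatorname{Re}(C_\tau e^{-(a+i\omega_\tau)\ell})$,
\[
-\langle\psi_j,\Res_s\rangle=F_{\tau(j)}(\ell_{j-1})-F_{\tau(j)}(\ell_j)+O(e^{-3a\Lambda/2}).
\]
The terms with $\ell_0$ and $\ell_N$ are omitted.
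\end{lemma}
\begin{proof}
Put $s_j=0$, drop the index $\tau=\tau(j)$, and let $\Li^\pm$ be the linearizations at the constants $U(\pm\infty)$. Where the origin is the nearest kink, write $\bu_s=U+\phi_++\phi_-+\phi_{\rm far}$. Here $\phi_\pm$ are the tails of the two neighbors and $\phi_{\rm far}$ collects all other tails. Since $U$ and $U(\pm\infty)+\phi_\pm$ are steady states,
\[
\Res_s=\sum_\pm(\Li-\Li^\pm)\phi_\pm+O\Bigl(\sum_\pm|U-U(\pm\infty)|\,\phi_\pm^2+|\phi_+\phi_-|+|\phi_{\rm far}|\Bigr),
\]
where each factor in the remainder also stands for its derivatives. The operator $\Li-\Li^\pm$ has bounded coefficients, which are $O(e^{-a|x|})$ as $x\to\pm\infty$. Hence
\[
|\Res_s(x)|\le Ce^{-a\Lambda}e^{-a\operatorname{dist}(x,[s_1,s_N])}.
\]
Derivatives in $s$ obey the same bound, which proves the first claim.

In $\langle\psi_j,\Res_s\rangle$, the region $|x|>\Lambda/2$ contributes $O(e^{-3a\Lambda/2})$. So do the remainder above, a neighbor across the closing gap, and the subleading parts of the tails. The leading part of $\phi_+$ is $\operatorname{Re}(C_+e^{\nu(x-\ell_j)})$ with $C_+\ne0$, where $\Li^+e^{\nu x}=0$. Now $\Li^+$ has symbol $P(\nu)=-\Delta(U(+\infty)\nu)$, so $\nu=a+i\omega_\tau$. The right neighbor thus contributes $F_\tau(\ell_j)$, with
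\[
C_\tau=C_+\int_\RR\Psi\,(\Li-\Li^+)e^{\nu x}\,dx=C_+\int_\RR\Psi\,\Li e^{\nu x}\,dx .
\]
Since $\Li^*\Psi=0$, the last integral is a boundary term at $+\infty$. There $\Psi\sim C_*e^{-\nu x}+\bar C_*e^{-\bar\nu x}$ with $C_*\neq0$. The boundary term for the pair $(e^{-\mu x},e^{\nu x})$ is $\frac{P(\nu)-P(\mu)}{\nu-\mu}e^{(\nu-\mu)x}$. It vanishes for $\mu=\bar\nu$ and equals $P'(\nu)$ for $\mu=\nu$. Therefore $C_\tau=C_+C_*P'(\nu)\ne0$. Finally, as $\Psi$ is even, the symmetry $u(x)\mapsto-u(-x)$ shows that the left neighbor contributes $-F_\tau(\ell_{j-1})$.
\end{proof}

Since $\omega_2/\omega_1$ is irrational, there is a sequence $\Lambda\to\infty$ along which $e^{a\Lambda}F_1(\Lambda+y)$ and $e^{a\Lambda}F_2(\Lambda+y)$ converge to
\[
f(y)=|C_1|e^{-ay}\sin\omega_1y,\qquad g(y)=|C_2|e^{-ay}\sin\omega_2y .
\]

\begin{definition}
Let $f_j=f$ for odd $j$ and $f_j=g$ for even $j$. The \emph{chain} with mobilities $m_1,\dots,m_N\in\RR\setminus\{0\}$ is the vector field on $\RR^{N-1}$ given by
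\begin{equation}\label{eq:chain}
\dot y_j=\dot s_{j+1}-\dot s_j,\qquad\dot s_j=m_j\bigl(f_j(y_{j-1})-f_j(y_j)\bigr),
\end{equation}
where the terms with $y_0$ and $y_N$ are omitted. We call $1/m_j$ the \emph{friction} of kink $j$.
\end{definition}

\subsection{The reduction}

\begin{proposition}\label{prop:PDE}
If a chain with $N$ even and all mobilities equal to $1$ carries $X$, then the conclusion of Theorem~\ref{th:main} holds.
\end{proposition}
\begin{proof}
Fix a ball in $\RR^{N-1}$ containing the manifold that carries $X$. We consider the system
\begin{equation}\label{eq:ext}
\dot s_j=-\langle\varphi_j,v\rangle,\qquad\partial_tv=\F(\bu_s+v)+\sum_j\varphi_j\dot s_j=\Res_s+A_sv+\mathcal Q_s(v).
\end{equation}
Here $A_s=D\F(\bu_s)-\sum_j\varphi_j\langle\varphi_j,\cdot\rangle$, and $\mathcal Q_s:H^1\to L^2$ contains the quadratic and cubic terms. For any solution of~\eqref{eq:ext}, $\bu_s+v$ solves the PDE. To define the system for all $s\in\RR^N$, we replace $y$ in its coefficients by a bounded smooth function of $y$, equal to $y$ near the ball.

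\emph{The invariant graph.} Take a partition $\sum_{j=0}^N\chi_j^2=1$ with derivatives $O(1/\Lambda)$. For $j\ge1$, let $\chi_j$ equal $1$ within $\Lambda/8$ of $s_j$ and vanish beyond $\Lambda/4$. Apply~\eqref{eq:coer} to $\chi_jv$, and use $\bu_s=\pm1+o(1)$ on the support of $\chi_0$. The commutators are $O(\Lambda^{-1}\|v\|_{H^2}^2)$, so
\[
-\langle A_sv,v\rangle\ge c_1\|v\|_{H^2}^2
\]
for large $\Lambda$, with $c_1>0$. The semigroup of $-\partial_x^4-q\partial_x^2$ maps $L^2$ to $H^1$ with norm $O(t^{-1/4})$ for small $t$. All other terms in~\eqref{eq:ext} are smooth in $s$ and map $H^1$ to $L^2$. Hence there is a fixed $T$ such that $B(s)=e^{TA_s}$ has norm at most $\frac14$ on $H^1$, with uniformly bounded derivatives in $s$.

In the variable $e^{a\Lambda/2}v$, system~\eqref{eq:ext} differs from $\dot s=0$, $\partial_tv=A_sv$ by terms which are $O(\sqrt\Lambda e^{-a\Lambda/2})$ with all their derivatives. By Duhamel's formula, its time-$T$ map satisfies the assumptions of Lemma~\ref{lem:graph} with $j=k+1$. We obtain an attracting graph $v=w(s)$ with
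\begin{equation}\label{eq:w}
\|w\|_{C^{k+1}(\RR^N,H^1)}\le C\sqrt\Lambda e^{-a\Lambda}.
\end{equation}
Its characterization by backward orbits shows that it is invariant under the semiflow and under translations. In particular, the induced velocities $\dot s_j=-\langle\varphi_j,w(s)\rangle$ depend only on $y$.

\emph{The flow on the graph.} Let $y$ be in the ball, and pair the second equation of~\eqref{eq:ext} with $\psi_j$. By~\eqref{eq:w}, the left side and the term $\mathcal Q_s$ contribute $O(\Lambda e^{-2a\Lambda})$. Moreover, $\|D\F(\bu_s)^*\psi_j\|_2$ and $\langle\psi_j,\varphi_i\rangle-\delta_{ij}$ are $O(e^{-a\Lambda/2})$. Thus
\[
\dot s_j=-\langle\psi_j,\Res_s\rangle+O(e^{-5a\Lambda/4}).
\]
By Lemma~\ref{lem:law}, the difference between $e^{a\Lambda}\dot s_j$ and $e^{a\Lambda}\bigl(F_{\tau(j)}(\ell_{j-1})-F_{\tau(j)}(\ell_j)\bigr)$ is $O(e^{-a\Lambda/4})$ in $C^0$. By~\eqref{eq:w}, it is $O(\sqrt\Lambda)$ in $C^{k+1}$. It therefore tends to zero in $C^k$, by interpolation. Along our sequence of $\Lambda$, the induced field $e^{a\Lambda}\dot y$ converges in $C^k$ to the chain, uniformly in $L$. We fix $\Lambda$ so large that it carries $X$, through an embedding $\iota$, for all $L\ge(N+2)\Lambda$.

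\emph{Conclusion.} Set $\Phi(z)=\bu_s+w(s)$ and $c(z)=\dot s_1$, where $s_1=0$ and $y=\iota(z)$. The map $s\mapsto\bu_s+w(s)$ has partial derivatives $-\varphi_j+o(1)$, which are almost orthogonal, so it is an embedding on balls of a fixed size. Its value determines the kink positions modulo $L$ up to $o(1)$, since the first kink is the one that follows the long gap. This proves (i) and (ii).

For (iii), write the initial data as $\bu_s+v$ with $y\in\iota(M)$ and $v$ close to $w(s)$. By Lemma~\ref{lem:graph}, the solution of~\eqref{eq:ext} converges exponentially to a nearby orbit on the graph. The gaps of that orbit remain close to $\iota(M)$, so the cut-off is never active, and they converge exponentially to an orbit on $\iota(M)$. As $\dot s_1$ is a Lipschitz function of $y$, the positions converge as well, up to a constant shift.
\end{proof}

\section{From chains to ladders}\label{sec:chains}

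We now assemble kinks into simpler mechanical elements. Let $\by_l=l\pi/\omega_1$, $l\in\ZZ$, be the zeros of $f$, and let $\rho=-e^{-a\pi/\omega_1}$. For some constants $C_g>0$ and $\vartheta_0$,
\begin{equation}\label{eq:levels}
f(\by_l+\xi)=\rho^lf(\xi),\qquad g'(\by_l+\xi)=C_g|\rho|^le^{-a\xi}\cos(\omega_2\xi+\vartheta_l),\qquad\vartheta_l=\vartheta_0+l\pi\frac{\omega_2}{\omega_1}.
\end{equation}
As $l\to-\infty$ through either parity, the phases $\vartheta_l$ are dense modulo $2\pi$. The same statements hold with $f$ and $g$ exchanged. We refer to $f(y_j)$ and $g(y_j)$ as forces.

\subsection{Arbitrary mobilities}

\begin{lemma}\label{lem:mob}
If some chain with $N$ even carries $X$, then so does a chain with an even number of kinks and all mobilities equal to $1$.
\end{lemma}
\begin{proof}
After rescaling time, we may assume that all $|m_j|$ are as small as we wish. We replace the kinks one at a time. Consider a kink of type $1$ with mobility $m$, subject to forces $p^-$ from the left and $p^+$ from the right, so that its velocity is $m(p^--p^+)$. Type $2$ is treated in the same way.

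Set $h=m/(1-2m)$. By~\eqref{eq:levels}, there is a sequence of odd $l\to-\infty$ with $g'(\by_l)/f'(\by_l)\to h$. Along it, $\delta=-1/f'(\by_l)\to0^+$. Replace the kink by three kinks of types $1,2,1$ and mobility $1$, with inner gaps $\by_l+\delta\zeta_1$ and $\by_l+\delta\zeta_2$. Their velocities converge in $C^\infty_{\rm loc}$ to
\[
p^-+\zeta_1,\qquad h(\zeta_2-\zeta_1),\qquad-\zeta_2-p^+ .
\]
The consecutive differences of the velocities are $\delta\dot\zeta_1$ and $\delta\dot\zeta_2$. The limiting fast system is affine, with eigenvalues $-1$ and $-1-2h<0$. At its equilibrium, all three velocities equal
\[
\frac h{1+2h}(p^--p^+)=m(p^--p^+).
\]
Lemma~\ref{lem:fast} applies. The replacement preserves the alternation of types and the parity of $N$.
\end{proof}

\subsection{A weakly nonlinear damper}

Fix $l$ with $\cos\vartheta_l>0$. For small $p$, let $R_l(p)=f'(y)/g'(y)$, where $y$ is the solution of $f(y)=p$ near $\by_l$. Let $\gamma\ne0$, and choose $\gamma'$ with $\gamma'f'(\by_l)<0$ and $|\gamma'|<|\gamma|/3$. For $\sigma>0$, a \emph{triple} consists of three kinks of types $1,2,1$ with frictions
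\[
\gamma',\qquad-\sigma,\qquad\gamma''=\gamma-\gamma'+\sigma R_l(0).
\]

\begin{lemma}\label{lem:triple}
Let $\sigma$ be small, and let the constant external forces $(p^-,p^+)$ lie in a neighborhood of $0$ independent of $\sigma$. Then the triple has a linearly stable rigid motion with both gaps near $\by_l$. Its velocity $v$ satisfies $\gamma v=p^--p^+-e$, where $e$ is analytic in $(p^-,p^+,\sigma)$ near $0$ and
\begin{equation}\label{eq:e}
e=-\sigma v^0\bigl[R_l(p^--\gamma'v^0)-R_l(0)\bigr]+O(\sigma^2),\qquad v^0=\frac{p^--p^+}\gamma .
\end{equation}
\end{lemma}
\begin{proof}
A rigid motion with gaps $y_1,y_2$ satisfies $f(y_1)=p^--\gamma'v$, $f(y_2)=p^++\gamma''v$ and $g(y_1)-g(y_2)=-\sigma v$. With $G=g\circ f^{-1}$, so that $G'=1/R_l$, this reads
\[
G(p^--\gamma'v)-G(p^++\gamma''v)=-\sigma v .
\]
For $\sigma=0$ the solution $v=v^0$ is nondegenerate, so $v$ is analytic. The two arguments of $G$ differ by $e-\sigma R_l(0)v$, and expanding in $\sigma$ gives~\eqref{eq:e}.

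The Jacobian matrix of the equations for $(y_1,y_2)$ has trace $-\sigma^{-1}(g'(y_1)+g'(y_2))+O(1)$, which is negative. Its determinant is
\[
-\frac1\sigma\Bigl(\frac{f'(y_1)g'(y_2)}{\gamma'}+\frac{f'(y_2)g'(y_1)}{\gamma''}\Bigr)+O(1),
\]
which is positive because $g'(\by_l)>0$, $\gamma'f'(\by_l)<0$ and $|\gamma'|<|\gamma''|$.
\end{proof}

\subsection{Assembling a ladder}

\begin{definition}
A \emph{ladder} consists of $I+1$ sites with frictions $\gamma_j\ne0$, joined by $I$ linear springs with compliances $c_i\ne0$. All signs are allowed. Its state is the vector $p\in\RR^I$ of spring forces, and
\begin{equation}\label{eq:ladder}
c_i\dot p_i=v_{i+1}-v_i,\qquad\gamma_jv_j=p_{j-1}-p_j-e_j,\qquad p_0=p_{I+1}=0 .
\end{equation}
Each site is either simple, with $e_j=0$, or a triple, with $e_j=e_j(p_{j-1},p_j)$ as in Lemma~\ref{lem:triple}. The ladder is considered only where that lemma applies.
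\end{definition}

\begin{proposition}\label{prop:ladder}
If a ladder carries $X$, then so does a chain with $N$ even.
\end{proposition}
\begin{proof}
We proceed in three steps, each of which preserves the property of carrying $X$.

\emph{The sites.} Represent each simple site by a kink of type $1$, and each triple by its three kinks. Join them by linear springs of compliances $c_i/\delta$. The forces $p_i$ are then slow and the gaps inside the triples are fast. By Lemma~\ref{lem:triple}, the reduced system is~\eqref{eq:ladder}, so Lemma~\ref{lem:fast} applies. We fix $\delta$.

\emph{The springs.} Consider one spring, with force $\xi/c$ at elongation $\xi$. Let $l\to-\infty$ with $\cos\vartheta_l\ge\frac12$ and $\rho^lc>0$, and choose integers $N'\to\infty$ such that $\rho^lf'(0)/(2N')\to1/c$. Then
\[
f\Bigl(\by_l+\frac\xi{2N'}\Bigr)=\rho^lf\Bigl(\frac\xi{2N'}\Bigr)\longrightarrow\frac\xi c\qquad\text{in }C^\infty_{\rm loc}.
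\]
By openness, we may use the left side as the force, for a fixed $l$ and $N'$.

Now replace this spring by $2N'-1$ kinks of types $2,1,\dots,2$, with mobilities $-1/(\delta f_i'(\by_l))$, where $\delta$ is a new small parameter. Let $\xi$ be the sum of the $2N'$ gaps minus $2N'\by_l$. Let $\zeta_i$ be the displacement of the $i$-th new kink from the equally spaced configuration. Then $\xi$ is slow and
\[
\delta\dot\zeta_i=\frac{f_i(y_i)-f_i(y_{i-1})}{f_i'(\by_l)}+O(\delta),
\]
where $y_{i-1}$ and $y_i$ are the adjacent gaps. The limiting fast system has the equilibrium $\zeta=0$. Since $\xi/(2N')$ is small, its linearization is a positive diagonal matrix times the Dirichlet second difference matrix, and is therefore stable. At $\zeta=0$, both end kinks feel the force $f(\by_l+\xi/(2N'))$, so Lemma~\ref{lem:fast} applies. Treating all springs in turn yields a chain which starts and ends with type $1$.

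\emph{The parity.} Append a kink of type $2$ with gap $\by+\zeta$ and mobility $-1/(\delta g'(\by))$, where $\by$ is a zero of $g$. Then $\delta\dot\zeta=-g(\zeta)/g'(0)+O(\delta)$. The force $f(\by+\zeta)$ on the previous kink tends to zero in $C^\infty_{\rm loc}$ as $\by\to+\infty$. Lemma~\ref{lem:fast} applies once more.
\end{proof}

\section{Ladders carry every vector field}\label{sec:ladders}

It remains to construct a ladder which carries $X$. We first replace $X$ by a scalar ODE, and then obtain that ODE by unfolding a Jordan block.

\subsection{A scalar equation}

\begin{lemma}\label{lem:scalar}
There are $d\geq1$, $K\ge2$ and a polynomial $Q$ in $d$ variables, all of whose terms have degree between $2$ and $K$, with the following property. For every $n>d$ there is $\mu>0$ such that
\begin{equation}\label{eq:scalar}
\partial_t^d(\partial_t+\mu)^{n-d}Y=\mu^{n-d}Q\bigl(Y,\dots,Y^{(d-1)}\bigr),
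\end{equation}
viewed as a vector field on $\RR^n$, carries $X$.
\end{lemma}
\begin{proof}
Let $d=2\dim M+1$. Takens' theorem~\cite[Theorem~3]{Tak} states that, for a generic smooth vector field $X_0$ and function $h$ on $M$, the map $\iota=(h,X_0h,\dots,X_0^{d-1}h)$ is an embedding into $\RR^d$. Choose $\|X_0-X\|_{C^r}<\varepsilon$, and add a constant to $h$ so that $0\notin\N:=\iota(M)$. If $Q_0$ is smooth and $Q_0\circ\iota=X_0^dh$, then $\N$ is invariant for $Y^{(d)}=Q_0(Y,\dots,Y^{(d-1)})$, with induced field $X_0$.

We make $\N$ attracting by the Gramian feedback of control theory, see~\cite{Kom}. Let $\bar e(z)$ be the class of the last basis vector in $\RR^d/T_z\N$, and set
\[
e_t(z)=N^t(z)^{-1}\bar e(\phi^tz),\qquad W_z=\int_0^\infty e^{-2\mu_0t}\,e_t(z)\otimes e_t(z)\,dt .
\]
For large $\mu_0$, the integral converges in $C^k$. It is positive definite. Indeed, a covector annihilating every $e_t(z)$ generates a solution of the adjoint variational equation whose last component vanishes for $t\ge0$. As the system is in companion form, the other components vanish one after another.

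Add to $Q_0$ a $C^k$ function which vanishes on $\N$ and has normal derivative $\nu\mapsto-\langle W_z^{-1}\bar e(z),\nu\rangle$. Along an orbit, in the trivialization given by the unmodified $N^t$, we have
\[
\dot W=2\mu_0W-e_t\otimes e_t,\qquad\dot\nu=-\langle W^{-1}e_t,\nu\rangle e_t .
\]
Consequently
\[
\frac d{dt}\langle W^{-1}\nu,\nu\rangle=-2\mu_0\langle W^{-1}\nu,\nu\rangle-\langle W^{-1}e_t,\nu\rangle^2 .
\]
The normal bundle contracts at rate $\mu_0$, while the flow on $\N$ is unchanged. So~\eqref{eq:NA} holds for large $\mu_0$. By openness, we may replace the right side by a polynomial $Q$. As $0\notin\N$, we may also arrange that $Q(0)=0$ and $DQ(0)=0$.

Finally,~\eqref{eq:scalar} is equivalent to $Y^{(d)}=\zeta_1$, $\mu^{-1}\dot\zeta_i=\zeta_{i+1}-\zeta_i$ for $1\le i\le n-d$, with $\zeta_{n-d+1}=Q$. Lemma~\ref{lem:fast} concludes the proof.
\end{proof}

It is essential that $d$ and $K$ do not depend on $n$. We now fix
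\begin{equation}\label{eq:n}
n>2Kd(K+1),
\end{equation}
together with the corresponding $\mu$.

\subsection{Polynomial coordinates}

Given a ladder, define polynomials in $\lambda$ by $V_1=1$, $P_0=0$ and
\begin{equation}\label{eq:rec}
P_j=P_{j-1}-\gamma_jV_j,\qquad V_{j+1}=V_j+c_j\lambda P_j .
\end{equation}
Then $\deg V_j=\deg P_j=j-1$ and $V_j(0)=1$. Each step has determinant $1$, so $V_{j+1}$ and $P_j$ are coprime. Let $\chi=P_{I+1}$. The map
\[
p\mapsto\Xi=\sum_{i=1}^Ic_ip_iP_i
\]
is an isomorphism from $\RR^I$ onto $\RR[\lambda]/(\chi)$. Summing by parts twice in~\eqref{eq:ladder} gives, modulo $\chi$,
\begin{equation}\label{eq:Xi}
\dot\Xi=\sum_{j=1}^{I+1}\gamma_jv_jV_j=\lambda\Xi-\sum_je_jV_j .
\end{equation}
Let $v_j^0=(p_{j-1}-p_j)/\gamma_j$, and define the linear form $\Out(\Xi)=v^0_1$. For the linear ladder, in which all $e_j=0$, differentiation in time is multiplication by $\lambda$. Comparing~\eqref{eq:ladder} with~\eqref{eq:rec} then yields the linear identities
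\begin{equation}\label{eq:out}
p_j=\Out(P_j\Xi),\qquad v_j^0=\Out(V_j\Xi).
\end{equation}
In particular, the bilinear form $(P,\Xi)\mapsto\Out(P\Xi)$ is nondegenerate.

\subsection{The choice of the ladder}

Let $\Al=\RR[\lambda]/(\lambda^n)$. We call a pair $(V,P)\in\Al^2$ with $V(0)=1$ a \emph{state}. The state at site $j$ is $(V_j,P_{j-1})$ modulo $\lambda^n$.

\begin{lemma}\label{lem:reach}
Any state can be sent to any state by a nonempty finite sequence of steps~\eqref{eq:rec} with nonzero $\gamma_j$ and $c_j$.
\end{lemma}
\begin{proof}
Let $E$ be the matrix of $(V,P)\mapsto(0,V)$. Let $\mathcal G$ be the Lie group generated by the one-parameter groups $\exp(\gamma E)$ and $\exp(c\lambda E^T)$. Taking repeated brackets with $[\lambda E^T,E]$ shows that its Lie algebra contains $\lambda^iE$ for $i\ge0$ and $\lambda^iE^T$ for $i\ge1$. So we can add to $P$ any multiple of $V$, and to $V$ any multiple of $\lambda P$. The moves $(V,P)\to(V,1)\to(1,1)$ show that $\mathcal G$ is transitive on states.

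The products of steps with nonzero parameters form a dense semigroup $\Sigma\subset\mathcal G$. By Sard's theorem, the product map for some number of steps has full rank somewhere. By analyticity it has full rank on a dense set, so $\Sigma$ has nonempty interior. For any $g_0\in\mathcal G$, the open set $g_0(\operatorname{int}\Sigma)^{-1}$ meets $\Sigma$. Hence $\Sigma=\mathcal G$.
\end{proof}

Let $\mathcal P$ be the space of polynomial maps from the dual space $\Al^*$ to $\Al$, all of whose terms have degree between $2$ and $K$. For a state $(V,P)$ and an integer $l$ with $\cos\vartheta_l>0$, let $T_{V,P,l}\in\mathcal P$ be the Taylor polynomial of degree $K$ of
\begin{equation}\label{eq:T}
Z\mapsto Z(V)\bigl[R_l(Z(P))-R_l(0)\bigr]V .
\end{equation}

\begin{lemma}\label{lem:span}
There are finitely many maps $T_{V,P,l}$ whose convex hull is a neighborhood of $0$ in $\mathcal P$.
\end{lemma}
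\begin{proof}
By~\eqref{eq:levels}, $R_l(p)=(-1)^lS_{\vartheta_l}(\rho^{-l}p)$, where
\[
S_\vartheta(p)=\frac{e^{a\xi}f'(\xi)}{C_g\cos\vartheta\,\cos\omega_2\xi}\cdot\frac1{1-\tan\vartheta\,\tan\omega_2\xi},\qquad\xi=f^{-1}(p)\text{ near }0 .
\]
The coefficient of $p^i$ in $S_\vartheta\cos\vartheta$ is a polynomial in $\tan\vartheta$ of degree exactly $i$. We can therefore fix $\vartheta$, with $\cos\vartheta>0$, such that the coefficients of $p,\dots,p^{K-1}$ are all nonzero.

Let $\mathcal P'\subset\mathcal P$ be the span of the Taylor polynomials of~\eqref{eq:T} with $S_\vartheta$ in place of $R_l$. Rescaling $P$ separates the degrees, so $\mathcal P'$ contains $Z(V)Z(P)^iV$ for $1\le i\le K-1$. By homogeneity and continuity, this holds for all $V\in\Al$. By polarization, $\mathcal P'$ contains
\[
\Theta(Z)\bigl(Z(V')V+Z(V)V'\bigr)
\]
for every homogeneous scalar polynomial $\Theta$ of degree $i$. Now let $\Theta$ have degree $i-1$. Modulo $\mathcal P'$, the expression $\Theta(Z)Z(V')Z(V'')V$ is antisymmetric in $(V,V')$ and symmetric in $(V',V'')$, so it vanishes. Thus $\mathcal P'=\mathcal P$.

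Choose a basis of $\mathcal P$ among these Taylor polynomials. Each basis element, and its negative, is a limit of maps $T_{V,\rho^lP,l}$, with $\vartheta_l\to\vartheta$ through even and odd $l$ respectively. Sufficiently close approximations have the required property.
\end{proof}

By Lemma~\ref{lem:reach}, we can choose frictions and compliances $\gamma_j,c_j$, $1\le j\le I_0$, such that the states from Lemma~\ref{lem:span} occur at distinct sites $j\le I_0$. These sites will be triples, with the corresponding integers $l_j$, and all other sites will be simple. We fix their parameters $\gamma_j'$ so small that the conclusion of Lemma~\ref{lem:span} still holds for the maps $T_{V_j,P_{j-1}-\gamma_j'V_j,\,l_j}$.

The rest of the ladder serves to place the eigenvalues. The argument uses continued fractions, as in the classical synthesis of electrical ladder networks.

\begin{lemma}\label{lem:poles}
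There are $I$ and a stable polynomial $H$ with the following property. For every monic $\pi$ of degree $n$ close to $\lambda^n$, the part constructed so far can be completed to a ladder with $I$ springs and $\chi=\pi H$. The completion depends continuously on $\pi$.
\end{lemma}
\begin{proof}
Write $V=V_{I_0+1}$ and $P=P_{I_0}$. A completion with $i=I-I_0$ further springs gives $\chi=AV+BP$, where $A$ and $B$ have degree $i$ and $B(0)=1$. Denote coefficients by subscripts. The first parameters of the completion, and the pair $(A',B')$ of the remaining part, are recovered by
\[
\gamma=-A_i/B_i,\qquad A'=A+\gamma B,\qquad c=B_i/A'_{i-1},\qquad B'=B-c\lambda A' .
\]
The procedure ends with the pair $(-\gamma_{I+1},1)$. Conversely, any $(A,B)$ for which all leading coefficients in this procedure are nonzero comes from a completion. These pairs form a Zariski open subset of the affine space $\mathcal A=\{\deg A,\deg B\le i,\ B(0)=1\}$, on which the parameters are continuous.

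By Lemma~\ref{lem:reach}, there is a completion with $i\ge I_0+n$ whose last state is $(1,1)$. With $\gamma_{I+1}=1$, it satisfies $\lambda^n\mid\chi$. Hence completions are dense in the affine subspace $\mathcal A_0\subset\mathcal A$ defined by $\lambda^n\mid AV+BP$.

The affine map $(A,B)\mapsto AV+BP$ sends $\mathcal A$ onto all polynomials of degree at most $I$. Indeed, since $V$ and $P$ are coprime, there is a solution with $\deg B<I_0$, and adding a multiple of $(-P,V)$ achieves $B(0)=1$. So a nonempty open subset of $\mathcal A_0$ gives $\chi=\lambda^nH$ with $H$ stable of degree $I-n$, and this subset contains a completion. An affine right inverse through that completion handles the nearby $\pi$.
\end{proof}

\subsection{Unfolding the Jordan block}

\begin{proposition}\label{prop:unfold}
There is a ladder which carries $X$.
\end{proposition}
\begin{proof}
For small $\delta\ge0$, apply Lemma~\ref{lem:poles} with $\pi_\delta=\lambda^d(\lambda+\delta\mu)^{n-d}$. Decompose $\Xi=(\Xi_c,\Xi_s)$ according to
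\[
\RR[\lambda]/(\chi)\simeq\RR[\lambda]/(\pi_\delta)\oplus\RR[\lambda]/(H).
\]
Let $Z$ be the linear form $P\mapsto\Out(P\Xi_c,0)$ on the first summand, and set $Z_i=Z(\lambda^i)$ for $0\le i<n$. Since $\Out$ is nondegenerate, $(Z,\Xi_s)$ are linear coordinates. They depend continuously on $\delta$, up to and including $\delta=0$.

Let $\sigma=(\sigma_j)$ be the small parameters of the triples. By~\eqref{eq:e}, \eqref{eq:Xi} and~\eqref{eq:out},
\begin{align}
\dot Z&=C_\delta Z+\sum_j\sigma_jE_j^\delta(Z)+O\bigl(|\sigma||\Xi_s|+|\sigma|^2\bigr),\label{eq:Z}\\
\dot\Xi_s&=\lambda\Xi_s+O\bigl(|\sigma|(|Z|^2+|\Xi_s|)+|\sigma|^2\bigr).\label{eq:Xis}
\end{align}
Here $C_\delta$ is the companion matrix of $\pi_\delta$. The maps $E_j^\delta$ vanish to second order at $0$ and depend continuously on $\delta$. Up to one linear isomorphism $\Al\to\RR^n$, the $E_j^0$ are the maps~\eqref{eq:T} for $(V_j,P_{j-1}-\gamma_j'V_j,l_j)$. All terms are analytic and uniformly bounded on a fixed complex neighborhood of $0$, so the estimates may be differentiated.

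Set
\[
\eta=\delta^{Kd},\qquad\varrho=\eta\delta^n(\eta\delta^{d-1})^{-K},\qquad Q_\delta(Z)=\eta\delta^n\mu^{n-d}Q\Bigl(\frac{Z_0}\eta,\frac{Z_1}{\eta\delta},\dots,\frac{Z_{d-1}}{\eta\delta^{d-1}}\Bigr).
\]
The coefficients of $Q_\delta$ are $O(\varrho)$, and $\varrho\to0$ by~\eqref{eq:n}. The conclusion of Lemma~\ref{lem:span} is stable under perturbation, so it holds for the Taylor polynomials of the $E_j^\delta$, uniformly for small $\delta$. Apply it to the degree $K$ Taylor polynomial of $(0,\dots,0,Q_\delta)-\varrho\sum_jE_j^\delta$. We obtain $\sigma_j\in[\varrho,C\varrho]$ such that
\[
\sum_j\sigma_jE_j^\delta(Z)=(0,\dots,0,Q_\delta(Z))+O(\varrho|Z|^{K+1}).
\]

Now put $Z_i=\eta\delta^iY_i$ and $\Xi_s=\varrho\zeta$, and use the time $\delta t$. Then~\eqref{eq:Z} becomes the first-order system for~\eqref{eq:scalar}, with $Y_i=Y^{(i)}$, up to an error. On bounded sets of $(Y,\zeta)$, this error and its derivatives are at most a constant times
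\[
\frac{\varrho\eta^{K+1}+\varrho^2}{\eta\delta^n}=\delta^K+\delta^{\,n+Kd-2K(Kd+d-1)},
\]
which tends to zero by~\eqref{eq:n}. Equation~\eqref{eq:Xis} becomes $\delta\dot\zeta=\lambda\zeta+O(\eta^2+\varrho)$. Multiplication by $\lambda$ on $\RR[\lambda]/(H)$ is a fixed stable matrix. By Lemmas~\ref{lem:scalar} and~\ref{lem:fast}, the ladder carries $X$ for small $\delta$. On the invariant manifold we have $p=O(\eta+\varrho)$, so it lies in the region where Lemma~\ref{lem:triple} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Proposition~\ref{prop:unfold} gives a ladder which carries $X$. Proposition~\ref{prop:ladder} and Lemma~\ref{lem:mob} turn it into a chain with unit mobilities and an even number of kinks. Proposition~\ref{prop:PDE} then gives the result.
\end{proof}

\section{Applications}\label{sec:appl}

In this section $\alpha$ and $\beta$ are fixed as in Theorem~\ref{th:main}. Any property of flows which holds on a nonempty $C^r$-open set occurs in~\eqref{eq:PDE}, modulo translations. We give two instances.

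\subsection{Strange attractors}

\begin{corollary}
Let $n\ge1$. For all sufficiently large $L$, including $L=\infty$, equation~\eqref{eq:PDE} has an attractor on which the flow modulo translations is a transitive Anosov flow with $n$ expanding directions. It also has a geometric Lorenz attractor modulo translations. Each of these attracts an open set of initial data.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{th:main} to the geodesic flow of a closed hyperbolic manifold of dimension $n+1$, which is structurally stable~\cite{Ano}. For the second claim, use a vector field on $S^3$ with a geometric Lorenz attractor, which persists under perturbation~\cite{GW}.
\end{proof}

On the line, a single semiflow therefore has strange attractors of unbounded dimension, all made of localized perturbations of one stable constant state.

\subsection{Connecting orbits}

\begin{corollary}
Let $X$ be a Morse--Smale vector field on a closed manifold. For all sufficiently large $L$, including $L=\infty$, equation~\eqref{eq:PDE} has an attracting invariant manifold on which the flow modulo translations is topologically equivalent to that of $X$.
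\end{corollary}
\begin{proof}
Morse--Smale vector fields are structurally stable~\cite{PS}.
\end{proof}

The equilibria of $X$ correspond to traveling or standing waves. Every configuration of saddle-to-saddle connections of a Morse--Smale flow thus occurs between such waves.

\begin{remark}
The smallness of $q$ was only needed to perturb from Lemma~\ref{lem:kink0}. Suppose that, for some $\alpha>3/2$, the Swift--Hohenberg equation has an odd kink whose linearization is nonpositive with a one-dimensional kernel. Then the proof applies to that $\alpha$ and to all small $\beta$ outside a countable set.

The argument gives no useful bound on $L_0$, and the time scale $1/\kappa$ is exponentially large in the spacing of the kinks. It does not cover the Kuramoto--Sivashinsky equation itself, whose constant states are unstable.
\end{remark}

\begin{thebibliography}{99}\small
\bibitem{Ano} D.~V. Anosov. Geodesic flows on closed Riemannian manifolds of negative curvature. \emph{Proc. Steklov Inst. Math.} 90, 1967.
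\bibitem{BB} J.~B. van den Berg and M.~Breden. A simple rigorous integrator for semilinear parabolic PDEs. arXiv:2601.05146, 2026.
\bibitem{Cad} M.~Cadiot. The Navier--Stokes equations are chaotic. arXiv:2612.09214, 2026.
\bibitem{Waves} Chaotic waves serve as universal pattern generators. Preprint, arXiv:2109.01245, 2021.
\bibitem{CHR} M.~Chirilus-Bruckner, P.~van Heijster and J.~D.~M. Rademacher. Chaotic motion and singularity structures of front solutions in multi-component FitzHugh--Nagumo-type systems. arXiv:2406.04458, 2024.
\bibitem{CL} E.~A. Coddington and N.~Levinson. \emph{Theory of Ordinary Differential Equations}. McGraw-Hill, 1955.
\bibitem{CR} J.~Cotler and J.~Rubinfien. Turing's equations are Turing universal. arXiv:2612.19500, 2026.
\bibitem{DP} E.~N. Dancer and P.~Pol\'a\v cik. Realization of vector fields and dynamics of spatially homogeneous parabolic equations. \emph{Mem. Amer. Math. Soc.} 140, 1999.
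\bibitem{Ei} S.-I. Ei. The motion of weakly interacting pulses in reaction-diffusion systems. \emph{J. Dynam. Differential Equations} 14:85--137, 2002.
\bibitem{Fen71} N.~Fenichel. Persistence and smoothness of invariant manifolds for flows. \emph{Indiana Univ. Math. J.} 21:193--226, 1971.
\bibitem{Fen79} N.~Fenichel. Geometric singular perturbation theory for ordinary differential equations. \emph{J. Differential Equations} 31:53--98, 1979.
\bibitem{FMP} B.~Fiedler and J.~Mallet-Paret. A Poincar\'e--Bendixson theorem for scalar reaction diffusion equations. \emph{Arch. Rational Mech. Anal.} 107:325--345, 1989.
\bibitem{FP} B.~Fiedler and P.~Pol\'a\v cik. Complicated dynamics of scalar reaction diffusion equations with a nonlocal term. \emph{Proc. Roy. Soc. Edinburgh Sect. A} 115:167--192, 1990.
\bibitem{GW} J.~Guckenheimer and R.~F. Williams. Structural stability of Lorenz attractors. \emph{Publ. Math. IH\'ES} 50:59--72, 1979.
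\bibitem{HPS} M.~W. Hirsch, C.~C. Pugh and M.~Shub. \emph{Invariant Manifolds}. Lecture Notes in Math. 583, Springer, 1977.
\bibitem{Kom} V.~Komornik. Rapid boundary stabilization of linear distributed systems. \emph{SIAM J. Control Optim.} 35:1591--1613, 1997.
\bibitem{PS} J.~Palis and S.~Smale. Structural stability theorems. \emph{Proc. Sympos. Pure Math.} 14:223--231, 1970.
\bibitem{PT} L.~A. Peletier and W.~C. Troy. \emph{Spatial Patterns: Higher Order Models in Physics and Mechanics}. Birkh\"auser, 2001.
\bibitem{Pol} P.~Pol\'a\v cik. High-dimensional $\omega$-limit sets and chaos in scalar parabolic equations. \emph{J. Differential Equations} 119:24--53, 1995.
\bibitem{Tak} F.~Takens. Detecting strange attractors in turbulence. Lecture Notes in Math. 898, pages 366--381, Springer, 1981.
\bibitem{TZ} D.~Turaev and S.~Zelik. Analytical proof of space-time chaos in Ginzburg--Landau equations. \emph{Discrete Contin. Dyn. Syst.} 28:1713--1751, 2010.
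\bibitem{Vak} S.~Vakulenko. Complex attractors and patterns in reaction--diffusion systems. \emph{J. Dynam. Differential Equations} 30:175--207, 2018.
\bibitem{WZ} D.~Wilczak and P.~Zgliczy\'nski. A geometric method for infinite-dimensional chaos: symbolic dynamics for the Kuramoto--Sivashinsky PDE on the line. \emph{J. Differential Equations} 269:8509--8548, 2020.
\bibitem{ZM} S.~Zelik and A.~Mielke. Multi-pulse evolution and space-time chaos in dissipative systems. \emph{Mem. Amer. Math. Soc.} 198, 2009.
\end{thebibliography}

\end{document}
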